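\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}
\title[Non-abelian finiteness]{Non-abelian finiteness for proper rigid-analytic varieties}
\author{Claude}
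\date{Autonomous unpublished manuscript}
\begin{abstract}
For any proper rigid-analytic variety over an algebraically closed $p$-adic field, and any $n$, we prove that a single finitely generated subgroup of the fundamental group has dense image in all $p$-adic and mod $p$ representations of dimension $n$. The main step is a bound, polynomial in $q$, for the number of local systems of rank $n$ over $\F_q$. Nothing is assumed about formal models.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a complete algebraically closed extension of $\Q_p$, let $X$ be a connected proper rigid-analytic variety over $C$, and let $\pi=\pi_1(X,x)$ be its profinite \'etale fundamental group. Scholze's $p$-adic Hodge theory rests on the finiteness of the cohomology of $\F_p$-local systems on a smooth such $X$, \cite[Theorem 1.1]{Scholze}. For a compact complex manifold, the corresponding fact comes from a finite triangulation, which also shows that the fundamental group is finitely generated. One expects $\pi$ to be topologically finitely generated as well; this question, attributed to Zavyalov, is recorded in the introduction of \cite{AHLS}. For algebraic $X$, it is settled by comparison with the complex topology. In general there is no such comparison, and $X$ need not contain a single proper curve.

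We prove the expected finite generation for $p$-adic and mod $p$ representations of any fixed dimension.

\begin{thm}\label{ThmA}
For every $n\geq 1$, there is a finitely generated subgroup $\Gamma\subset\pi$ such that
\[
\rho(\Gamma)=\rho(\pi)
\]
for every discrete commutative ring $A$ in which $p$ is nilpotent, and every continuous representation $\rho:\pi\to\GL_n(A)$. Equivalently, the quotient of $\pi$ by the common kernel of all these representations is topologically finitely generated.
\end{thm}

The space $X$ may be singular, and no hypothesis is made on its reduction. Without properness the statement fails, already for the closed unit disc and $n=2$.

\begin{cor}\label{CorA}
For every $n\geq 1$, there are elements $\gamma_1,\ldots,\gamma_s\in\pi$ with the following property. For any nonarchimedean field $E$ of residue characteristic $p$, the functor
\[
\rho\mapsto(\rho(\gamma_1),\ldots,\rho(\gamma_s))
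\]
from continuous $E$-linear representations of $\pi$ of dimension $\leq n$ to representations of the free group on $s$ letters is fully faithful.
\end{cor}

Thus the $n$-dimensional $p$-adic representations of $\pi$, which in general have infinitely many different reductions modulo $p$, all lie in one algebraic variety $\GL_n^s$.

These statements do not follow formally from the finiteness of $H^1$. A group of the form $\prod_{\nu\geq 2}\mathrm{SL}_2(\F_{p^\nu})^{k(\nu)}$ has finite $H^1$ with coefficients in every finite module, however fast $k(\nu)$ grows. To exclude such quotients, one has to count local systems, and this is our main result. For a finite group $G$, let $\lambda(G)$ be the Frattini length of a Sylow $p$-subgroup, i.e. the least length of a subnormal series of it with elementary abelian quotients.

\begin{thm}\label{ThmB}
There is a constant $c$, depending only on $X$, such that for all $n\geq 1$, $e\geq 0$ and all powers $q$ of $p$, the number of continuous homomorphisms $\rho:\pi\to\GL_n(\F_q)$ with $\lambda(\rho(\pi))\leq e$ is at most
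\[
q^{c^{e+1}n^2}\ .
\]
In particular, as $\lambda(\GL_n(\F_q))\leq\lceil\log_2 n\rceil$, there is a constant $c'$, depending only on $X$, such that
\[
|\Hom(\pi,\GL_n(\F_q))|\leq q^{c'n^{c'}}\ .
\]
\end{thm}

For fixed $e\geq 1$, the shape of the bound is optimal: the group $\Z/p$ already has at least $q^{\lfloor n^2/4\rfloor}$ homomorphisms to $\GL_n(\F_q)$. The exponent $n^2$ leads to a finiteness statement in which the dimension is unrestricted. Let $\pi_e$ be the largest quotient of $\pi$ all of whose finite quotients satisfy $\lambda\leq e$, so that $\pi=\varprojlim_e\pi_e$.

\begin{thm}\label{ThmC}
For every $e\geq 0$, the completed group algebra $\Z_p[[\pi_e]]$ is topologically finitely generated as a $\Z_p$-algebra.
\end{thm}

\begin{rem}
We fall short of proving that $\pi$ itself is topologically finitely generated. That is equivalent to Theorem \ref{ThmA} with a number of generators independent of $n$, and ours grows with $n$. We also prove no analogue of Theorem \ref{ThmB} for coefficients of characteristic $\ell\neq p$.
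\end{rem}

Here is an outline of the proof of Theorem \ref{ThmB}. By almost purity, a local system $\LL$ gives an almost projective module $\LL\otimes\OO^+/p$ over a perfectoid cover of a chart of $X$. We first show that, up to a small power of $p$, this happens at a finite level of the toric tower which depends only on $e$. The order of the monodromy group plays no role, which is essential as $q$ is unbounded. At this level, a Schwarz lemma cuts the number of generators down to a constant multiple of $n$. The Frobenius and the descent datum then become matrices of that size. After shrinking the charts, their entries lie, modulo $p$, in a fixed finite-dimensional space of functions. So $\LL$ is encoded by $O(n^2\log q)$ elements of $C$, subject to congruences of degree at most $p+2$.

These congruences define an affinoid domain $\cT$. Over each relevant connected component $\cT^0$, we solve a Lang equation to obtain a local system on $X\times\cT^0$. As $X$ is proper, all its fibres are isomorphic. It remains to count the connected components of $\cT$, for which B\'ezout's theorem suffices.

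The closest earlier results are the following. Scholze's theorem implies that, for smooth $X$, every open subgroup of $\pi$ has a finitely generated maximal pro-$p$ quotient. Achinger, H\"ubner, Lara and Stix, \cite{AHLS}, prove that the tame quotient of $\pi$ is finitely generated; the representations considered here are in general wildly ramified along the special fibre. We use their theorem once, for abelian covers of degree prime to $p$. The combination of almost purity with nested affinoid covers is taken from \cite[Section 5]{Scholze}, where the use of nested covers follows Kiehl, \cite{Kiehl}. The decay of the different in a toric tower and the use of normalized traces go back to Tate and Faltings, \cite{Tate}, \cite{Faltings}. That covers of a disc split on a smaller disc is a principle due to Dwork--Robba and L\"utkebohmert, cf. \cite{Luetkebohmert}, and the recovery of a local system from a Frobenius module is modelled on \cite[Proposition 4.1.1]{Katz}.

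Section \ref{Purity} contains the uniform version of almost purity. Section \ref{Matrices} encodes local systems by matrices, and Section \ref{Counting} proves Theorem \ref{ThmB}. The other results are deduced in Section \ref{Applications}. A few general facts are gathered in Section \ref{Miscellany}.

Throughout, $\mm\subset\OO_C$ is the maximal ideal. Reduced affinoid algebras carry the supremum norm, and the norm of a matrix or tuple is the maximum of the norms of its entries. All radii are taken in $|C^\times|$.

\section{Almost purity at finite level}\label{Purity}

Let $\T$ be the affinoid torus with ring of functions $C\langle T_1^{\pm1},\ldots,T_d^{\pm1}\rangle$, and let $\T_m\to\T$ be the cover obtained by extracting $p^m$-th roots of the coordinates. For a space $Y$ over $\T$, write $Y_m=Y\times_\T\T_m$.

\begin{thm}\label{UniformPurity}
Let $U\to\T$ be finite \'etale, and let $\theta>1$. There is an integer $m_0$ with the following property. Let $G$ be a finite group with $\lambda(G)\leq e$, let $Y\to U$ be a $G$-torsor, and put $m=2e+m_0$. Then there are finitely many elements $x_j,y_j\in\OO(Y_m)$ and an element $z\in\OO(Y_m)$, all of norm $\leq\theta$, such that
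\[
\sum_{g\in G}g(z)=1\ ,\qquad \Big\|\sum_j x_j\,g(y_j)-\delta_{g,1}z\Big\|\leq|p|\quad\text{for all }g\in G\ .
\]
\end{thm}

The proof needs two lemmas. The first one bounds derivations.

\begin{lem}\label{Derivations}
Given $U$ and $s<1$, there is an $m_0$ such that for all $G$, $Y$ and $m=2e+m_0$ as above, the logarithmic derivations $\partial_1,\ldots,\partial_d$ with respect to the coordinates of $\T_m$ have operator norm $\leq s^{-1}$ on $\OO(Y_m)$.
\end{lem}

\begin{proof}
Let $K$ be the completed residue field of the Gauss point of $\T$, let $C'$ be a completed algebraic closure of $K$, and let $t\in\T(C')$ be the tautological point. For $r<1$, let $\D_t(r)\subset\T_{C'}$ be the closed polydisc of radius $r$ around $t$. Every $f\in\OO(\T)$ satisfies
\[
\|f-f(t)\|_{\D_t(r)}\leq r\|f\|=r|f(t)|\ .
\]
Hence restriction extends to an isometric homomorphism $K\to\OO(\D_t(r))$ satisfying the same inequality. By Hensel's lemma, it extends further to any finite unramified extension of $K$. The value group of $K$ is divisible, so its inertia group is pro-$p$. It follows that the monodromy group over $\D_t(r)$ of any finite \'etale cover of $\T$ is a $p$-group.

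A $\Z/p$-torsor over $\D_t(r)$ is obtained by extracting a $p$-th root of a function $1+u$ with $u(t)=0$ and $\|u\|<1$. On $\D_t(|p|^2r)$ we have $\|u\|<|p|^2\leq|p|^{p/(p-1)}$, so the torsor splits there. Thus multiplying the radius by $|p|^2$ replaces a monodromy $p$-group by a subgroup of its Frattini subgroup.

Fix $r_0\leq|p|$ such that $U$ splits completely over $\D_t(r_0)$. On each sheet, the monodromy of $Y$ is a $p$-subgroup of $G$. Therefore $Y\to\T$ splits completely over $\D_t(|p|^{2e}r_0)$.

From $|x^p-1|\leq\max(|x-1|^p,|p||x-1|)$, we get an $m_0$ such that $|x-1|\leq s$ implies $|x^{p^{k+m_0}}-1|\leq|p|^kr_0$ for all $k\geq 0$. Let $t_m\in\T_m(C')$ be a lift of $t$. Then $Y_m$ splits completely over the polydisc of radius $s$ around $t_m$. By Cauchy's estimate,
\[
|\partial_if(y)|\leq s^{-1}\|f\|
\]
for all $f\in\OO(Y_m)$ and all $y\in Y_m(C')$ above $t_m$. These points compute the norm on $\OO(Y_m)$, since $t_m$ lies over the Gauss point of $\T_m$.
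\end{proof}

Let $A\subset\OO(\T_m)$ and $B\subset\OO(Y_m)$ be the subrings of elements of norm $\leq1$. For the rest of this section, $T_1,\ldots,T_d$ denote the coordinates of $\T_m$.

\begin{lem}\label{Codifferent}
In the situation of Lemma \ref{Derivations}, any $f\in B[1/p]$ with $\tr(fB)\subset A$ has norm $\leq s^{-d}$.
\end{lem}

\begin{proof}
The ring $B$ is finite over $A$ by \cite[6.4.1, Corollary 5]{BGR}, and $B/\mm B$ is reduced of pure dimension $d$. So there is $a\in A$ of norm $1$ such that $B'=B\langle a^{-1}\rangle$ defines a smooth formal scheme over $\OO_C$. The map $B\to B'$ is isometric. Being a finite map between smooth formal schemes of the same dimension, $A'=A\langle a^{-1}\rangle\to B'$ is flat and a local complete intersection. Its different is therefore generated locally by the Jacobian determinant, by a theorem of Tate, \cite[Appendix]{MazurRoberts}. In other words, $\tr(fB')\subset A'$ if and only if
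\[
f\,d\log T_1\wedge\cdots\wedge d\log T_d\in\hat\Omega^d_{B'/\OO_C}\ .
\]
This module is generated over $B'$ by the forms $db_1\wedge\cdots\wedge db_d$ with $b_j\in B$. Hence $f$ is a $B'$-linear combination of determinants $\det(\partial_ib_j)$, and these have norm $\leq s^{-d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{UniformPurity}]
Choose $s<1$ with $s^{-d-2}\leq\theta$, and take $m_0$ from Lemma \ref{Derivations}. Let $A_\infty=\OO_C\langle T_i^{\pm1/p^\infty}\rangle$, and let $B_\infty$ be the ring of powerbounded elements in $B\otimes_AA_\infty[1/p]$. By the almost purity theorem, \cite[Theorem 7.9]{Perfectoid}, $B_\infty$ is almost finite \'etale over $A_\infty$. In particular, the idempotent of the diagonal almost lies in $B_\infty\otimes_{A_\infty}B_\infty$. So for any $\eta\in\mm$, there are finitely many $x_j',y_j'\in B_\infty$ with
\[
\sum_jx_j'\,g(y_j')=\delta_{g,1}\eta\quad\text{for all }g\in G\ .
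\]
Let $I\subset B_\infty^G$ be the image of $\sum_{g}g$. Summing over $g$ gives $\eta\in IB_\infty$, and taking the product of the $G$-conjugates of such an expression gives $\eta^{|G|}\in I$. As $\eta$ was arbitrary, $I$ contains $\mm$. Now fix $\eta$ with $|\eta|=s$, and $z'\in B_\infty$ with $\sum_gg(z')=\eta$.

The $A$-module $A_\infty$ is the completed direct sum of the $AT^\alpha$, for $\alpha\in(\Z[1/p]\cap[0,1))^d$. Projection onto the term $\alpha=0$ induces a continuous $B$-linear map
\[
\pr:B_\infty[1/p]\to B[1/p]\ ,
\]
which commutes with $G$ and with traces. For $f\in B_\infty$ and $b\in B$, we have $\tr(b\pr(f))=\pr(\tr(bf))\in A$. By Lemma \ref{Codifferent}, $\|\pr(f)\|\leq s^{-d}$. Moreover, for all $f,f'\in B_\infty[1/p]$,
\[
\pr(ff')=\sum_\alpha\pr(T^{-\alpha}f)\pr(T^\alpha f')\ ,
\]
and the series converges. Put
\[
z=\eta^{-1}\pr(z')\ ,\quad x_{j,\alpha}=\eta^{-2}\pr(T^{-\alpha}z'x_j')\ ,\quad y_{j,\alpha}=\pr(T^\alpha y_j')\ .
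\]
These elements have norm $\leq\theta$, and they satisfy $\sum_gg(z)=1$ and $\sum_{j,\alpha}x_{j,\alpha}\,g(y_{j,\alpha})=\delta_{g,1}z$. A sufficiently long finite partial sum does what is required.
\end{proof}

\section{Local systems and matrices}\label{Matrices}

In this section, $X$ is smooth, proper and connected, of dimension $d\geq1$. Let $\D(r)\subset\T$ be the closed polydisc of radius $r<1$ around $1$. We use charts of the following kind; the construction is that of Achinger, \cite[Proposition 6.6.1]{Achinger}.

\begin{lem}\label{Charts}
There are a finite disjoint union $U$ of affinoid open subsets of $X$, a finite \'etale map $h:U\to\T$ and some $r<1$, such that $h^{-1}(\D(r))\to X$ is surjective.
\end{lem}

\begin{proof}
Let $x$ be a point of the Berkovich space of $X$. As $X$ is proper, it has no boundary, cf. \cite{Temkin}, so $x$ has an affinoid neighbourhood $U_x$ with $x\in\mathrm{Int}(U_x/C)$. We may assume that $\Omega^1_{U_x}$ has a basis $df_1,\ldots,df_d$, with $\|f_i\|\leq1$. Choose a finite map $(u_1,\ldots,u_d):U_x\to\B^d$ to the unit polydisc, and put $h_i=u_i^{p^k}+pf_i$. The map $h=(h_i)$ is finite because its reduction is, \cite[6.3.5, Theorem 1]{BGR}. It is \'etale for large $k$, since
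\[
dh_i=p\,(df_i+p^{k-1}u_i^{p^k-1}du_i)\ .
\]
The interior point $x$ maps into an open residue polydisc, which after a translation we take to be the one containing $1$. Replace $U_x$ by $h^{-1}(\T)$. For $r$ close to $1$, the set $h^{-1}(\D(r))$ is a neighbourhood of $x$, and finitely many of these cover $X$.
\end{proof}

Fix $U$ and $h$, and radii $\max(r,|p|)\leq r_2<r_1<1$. For an integer $m\geq 0$, let $V=U\times_\T\T_m$, and let
\[
V_2\subset V_1\subset V
\]
be the preimages of $\D(r_2)\subset\D(r_1)\subset\T$. These are affinoids, and $V_2\to X$ is an \'etale cover. From now on, $c$ stands for a constant depending only on $X$, which may change from one occurrence to the next.

\begin{lem}\label{Compactness}
\begin{enumerate}
\item[(i)] There is an integer $w\leq cp^m$ such that any $f\in\OO(V)$ which vanishes to order $\geq w$ at all points above $1\in\T_m$ satisfies $\|f\|_{V_1}\leq|p|\,\|f\|$.
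\item[(ii)] There is a subspace $W\subset\OO(V_2)$ of dimension $\leq c^{m+1}$ such that the restriction of any $f\in\OO(V_1)$ lies within $|p|\,\|f\|$ of an element of $W$. There is a subspace $W'\subset\OO(V_2\times_XV_2)$ with the same properties relative to $V_1\times_XV_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) As $(x-1)^{p^m}\equiv x^{p^m}-1$ modulo $p$, the image of $V_1$ in $\T_m$ lies in the polydisc of radius $r'=r_1^{1/p^m}$ around $1$. The $k$-th coefficient of the characteristic polynomial of $f$ over $\T_m$ has norm $\leq\|f\|^k$, and vanishes to order $\geq kw$ at $1$. On that polydisc, it is therefore bounded by $(r'^{\,w}\|f\|)^k$. This gives $\|f\|_{V_1}\leq r_1^{w/p^m}\|f\|$.

(ii) Let $Z_i$ be either $h^{-1}(\D(r_i))$ or its fibre square over $X$. As $X$ is separated, $Z_2$ is a relatively compact subdomain of the reduced affinoid $Z_1$. Thus there is a surjection from a Tate algebra onto $\OO(Z_1)$ whose variables have norm $<1$ on $Z_2$, and the quotient norm is equivalent to the supremum norm. Truncating power series in degree $c(m+1)$, we find a subspace of $\OO(Z_2)$, of dimension polynomial in $m$, which approximates any $f\in\OO(Z_1)$ to within $|p|^{2dm+1}\|f\|$. The spaces in the statement are Kummer covers of $Z_i$ of degree at most $p^{2dm}$. Decomposing a function $f$ on the cover of $Z_1$ into characters, we write it as a sum of at most $p^{2dm}$ fixed monomials of absolute value $1$, with coefficients in $\OO(Z_1)$ of norm $\leq|p|^{-2dm}\|f\|$. The claim follows.
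\end{proof}

We need some notation for estimates. Let $\theta>1$ be an element of $|C^\times|$. We call a matrix \emph{bounded} if its norm is $\leq\theta^k$, and we write
\[
x\approx y\quad\text{if}\quad\|x-y\|\leq\theta^k|p|\ .
\]
In each instance, $k$ is an exponent depending only on $p$. Finitely many such exponents occur in this section and the next, and they are independent of $\theta$. We may thus fix $\theta$, depending only on $p$, such that $\theta^k<|p|^{-1/2}$ for all of them. By the ultrametric inequality, the sizes of matrices and the lengths of sums have no effect on these estimates.

Let $q=p^\nu$. For a reduced affinoid $Z$, put
\[
\OO_q(Z)=\prod_{i\in\Z/\nu}\OO(Z)\ ,\qquad \varphi((x_i)_i)=(x_{i-1}^p)_i\ .
\]
For $x\in\F_q$, let $[x]\in\OO_q(Z)$ be the tuple of Teichm\"uller lifts of the $x^{p^i}$. Then $\varphi([x])=[x]$. Both $\varphi$ and $[\,\cdot\,]$ are multiplicative, and are additive modulo $p$ on integral elements. We apply them to matrices entry by entry. For bounded matrices, $\varphi$ preserves the relation $\approx$, and
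\[
\varphi(x+y)\approx\varphi(x)+\varphi(y)\ ,\qquad\varphi(xy)\approx\varphi(x)\varphi(y)\ .
\]

Now fix $n$ and $e$. Take $m=2e+m_0$ as in Theorem \ref{UniformPurity}, and $w$ as in Lemma \ref{Compactness}, and set
\[
N=\deg(h)\,w^d\,n\leq c^{e+1}n\ .
\]
Let $\rho:\pi\to\GL_n(\F_q)$ be a representation whose image $G$ satisfies $\lambda(G)\leq e$. Let $Y\to X$ be the associated $G$-torsor, and $\LL_\rho$ the associated local system, so that $\LL_\rho(Y)=\F_q^n$ with the tautological action of $G$.

\begin{prop}\label{Frames}
There are bounded matrices $a$ and $b$ over $\OO_q(Y\times_XV_1)$, of sizes $n\times N$ and $N\times n$, such that for all $g\in G$,
\begin{equation}\label{FrameEq}
ab\approx1\ ,\qquad g(a)\approx[g^{-1}]\,a\ ,\qquad g(b)\approx b\,[g]\ .
\end{equation}
\end{prop}

\begin{proof}
Take $x_j,y_j,z\in\OO(Y\times_XV)$ from Theorem \ref{UniformPurity}, and put
\[
a_j=\sum_{g\in G}[g]\,g(x_j)\ ,\qquad b_j=\sum_{g\in G}[g^{-1}]\,g(y_j)\ .
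\]
These are bounded $n\times n$ matrices, which transform under $G$ as in \eqref{FrameEq}. Moreover,
\[
\sum_ja_jb_j=\sum_{g,g'}[g][g'^{-1}]\;g\Big(\sum_jx_j\,(g^{-1}g')(y_j)\Big)\approx\sum_gg(z)=1\ .
\]
So the block row $a=(a_j)$ and the block column $b=(b_j)$ satisfy \eqref{FrameEq} over $V$, but with an uncontrolled size $J$ in place of $N$. We reduce the size, treating each of the $\nu$ factors of $\OO_q$ separately.

We have $g(ba)\approx ba$ for all $g$. Hence
\[
P_0=\sum_gg(zba)\approx ba\ ,
\]
and $P_0$ is a $J\times J$ matrix over $\OO(V)$ with $P_0^2\approx P_0$. Iterating $x\mapsto3x^2-2x^3$ produces an idempotent matrix $P\approx P_0$ over $\OO(V)$. At any point, the endomorphism $Pba$ of the image of $P$ differs from the identity by an operator of norm $<1$. It is thus injective, and it factors through $a$. So $P$ has rank $\leq n$ everywhere.

Over the local ring at each of the $\deg(h)$ points of $V$ above $1\in\T_m$, choose a basis of the image of $P$. Let $\Lambda\subset C^J$ be the span of all Taylor coefficients of order $<w$ of these basis vectors. Then $\dim\Lambda\leq N$. As $\Lambda\cap\OO_C^J$ is a direct summand of $\OO_C^J$, there are matrices $S$ and $S'$ over $\OO_C$, of sizes $J\times N$ and $N\times J$, such that $SS'$ is the identity on $\Lambda$. The matrix $(1-SS')P$ vanishes to order $\geq w$ at all points above $1$. By Lemma \ref{Compactness} (i), we get on $Y\times_XV_1$
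\[
(1-SS')\,b\approx(1-SS')\,bab\approx(1-SS')\,Pb\approx0\ .
\]
Therefore $(aS)(S'b)\approx1$, and we may replace $(a,b)$ by $(aS,S'b)$.
\end{proof}

Let $\mathcal{E}$ be the $C$-vector space of triples $(F,F',H)$ of $N\times N$ matrices, where $F$ and $F'$ have entries in $W^\nu\subset\OO_q(V_2)$, and $H$ has entries in $W'^{\,\nu}\subset\OO_q(V_2\times_XV_2)$. It does not depend on $\rho$, and
\begin{equation}\label{Dimension}
\dim\mathcal{E}\leq c^{e+1}n^2\nu\ .
\end{equation}
Write $p_1,p_2:V_2\times_XV_2\to V_2$ for the projections, and also for their base changes.

\begin{cor}\label{Triples}
There is a bounded triple $t_\rho=(F,F',H)\in\mathcal{E}$ such that, after pullback to $Y$,
\[
F\approx b\,\varphi(a)\ ,\qquad F'\approx\varphi(b)\,a\ ,\qquad H\approx p_1^*b\cdot p_2^*a\ .
\]
It satisfies
\begin{equation}\label{Relations}
F'F\varphi(F)\approx\varphi(F)\ ,\qquad p_1^*F\cdot\varphi(H)\approx H\cdot p_2^*F\ .
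\end{equation}
\end{cor}

\begin{proof}
Let $u$ be one of $b\,\varphi(a)$, $\varphi(b)\,a$ and $p_1^*b\cdot p_2^*a$. By \eqref{FrameEq}, $g(u)\approx u$ for all $g\in G$. Hence $u\approx\sum_gg(zu)$, where in the third case $z$ is pulled back along $p_1$. The right-hand side is a matrix on $V_1$, respectively $V_1\times_XV_1$, and we approximate it using Lemma \ref{Compactness} (ii). Finally, as $ab\approx1$ and $\varphi(a)\varphi(b)\approx1$, both sides of the first relation are $\approx\varphi(b)\varphi^2(a)$, and both sides of the second are $\approx p_1^*b\cdot p_2^*\varphi(a)$.
\end{proof}

\section{Counting local systems}\label{Counting}

We keep the notation of Section \ref{Matrices}. Taking the differences of the two sides in \eqref{Relations} defines a polynomial map $\Delta:\mathcal{E}\to\mathcal{E}'$ of degree $\leq p+2$, where $\mathcal{E}'$ is some finite-dimensional space of pairs of matrices. Any finite-dimensional normed $C$-vector space has linear coordinates $(v_i)$ such that
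\[
\theta^{-1}\max|v_i|\leq\|v\|\leq\max|v_i|\ ,
\]
cf. \cite[2.6.1]{BGR}. Choose such coordinates on $\mathcal{E}$ and $\mathcal{E}'$. Let $\cT$ be the affinoid domain in the affine space attached to $\mathcal{E}$ defined by
\[
|t_i|\leq\theta^k\ ,\qquad|\Delta(t)_j|\leq\theta^k|p|\ .
\]
By Corollary \ref{Triples}, we can choose $k$, depending only on $p$, so that $\cT$ contains all points $t_\rho$. The universal triple $(F,F',H)$ over $\cT$ is bounded and satisfies \eqref{Relations}.

\begin{prop}\label{Components}
If $t_\rho$ and $t_{\rho'}$ lie in the same connected component of $\cT$, then $\LL_\rho\cong\LL_{\rho'}$.
\end{prop}

For the proof, we recover the local system from the equation $v=F\varphi(v)$.

\begin{lem}\label{Newton}
Let $Z$ be a reduced affinoid, and $F$ a bounded square matrix over $\OO_q(Z)$. If $v$ is a bounded vector with $F\varphi(v)\approx v$, then there is a unique vector $v^\natural$ with $F\varphi(v^\natural)=v^\natural$ and $\|v^\natural-v\|\leq|p|^{1/2}$. It satisfies $v^\natural\approx v$.
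\end{lem}

\begin{proof}
For $v',v''$ in the closed ball of radius $|p|^{1/2}$ around $v$, the binomial formula gives
\[
\|\varphi(v')-\varphi(v'')\|\leq\max\big(\|v'-v''\|^p,\ \theta^k|p|\,\|v'-v''\|\big)\leq|p|^{1/2}\|v'-v''\|\ .
\]
So $F\varphi$ is a contraction of this ball. Its fixed point lies within $\|F\varphi(v)-v\|$ of $v$.
\end{proof}

Let $R=\theta^k\geq1$ be a bound for the norm of the universal matrix $F'$. Let $\cS\to V_2\times\cT$ be the affinoid space of vectors $v\in\OO_q^N$ with $\|v\|\leq\theta R$ and $v=F\varphi(v)$.

\begin{lem}\label{FiniteEtale}
Every bounded solution of $v=F\varphi(v)$ has norm $\leq R$. The map $\cS\to V_2\times\cT$ is finite \'etale.
\end{lem}

\begin{proof}
For a bounded solution, the first relation in \eqref{Relations} gives
\[
\varphi(v)\approx\varphi(F)\varphi^2(v)\approx F'F\varphi(F)\varphi^2(v)\approx F'F\varphi(v)=F'v\ .
\]
Thus $\|v\|^p\leq\max(R\|v\|,1)$, and so $\|v\|\leq R$. Consequently $\cS$, which is closed in the relative polydisc of radius $\theta R$, lies in a strictly smaller relative polydisc. It is then proper over $V_2\times\cT$, and being affinoid, it is finite. The Jacobian matrix of $v-F\varphi(v)$ is $\approx1$, hence invertible.
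\end{proof}

Applying Lemma \ref{Newton} to universal solutions, we define morphisms
\[
\cS\times_{V_2\times\cT}\cS\to\cS\ ,\ (v,v')\mapsto(v+v')^\natural\ ,\qquad\gamma:p_2^*\cS\to p_1^*\cS\ ,\ v\mapsto(Hv)^\natural\ .
\]
Here $Hv$ is an approximate solution by the second relation in \eqref{Relations}, and the values lie in $\cS$ by Lemma \ref{FiniteEtale}. We also have the zero section, and $x\in\F_q$ acts on $\cS$ by $v\mapsto[x]v$.

\begin{lem}\label{Fibre}
The fibre of $\cS$ over $t_\rho$ is isomorphic to $\LL_\rho|_{V_2}$. Under this isomorphism, the operations above become the $\F_q$-vector space structure, and $\gamma$ becomes the descent datum for $V_2\to X$.
\end{lem}

\begin{proof}
We work over $Y\times_XV_2$, where $F\approx b\,\varphi(a)$. For $x\in\F_q^n$,
\[
F\varphi(b[x])\approx b\,\varphi(a)\varphi(b)[x]\approx b[x]\ ,
\]
so we get a section $\psi(x)=(b[x])^\natural$. We check that $\psi$ is bijective on the fibre at each $C$-point. It is injective, as $a\,\psi(x)\approx[x]$. Conversely, let $v$ be a point of the fibre, and put $u=av$. Then
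\[
u=aF\varphi(v)\approx\varphi(a)\varphi(v)\approx\varphi(u)\ .
\]
The exact solutions of $u=\varphi(u)$ are the vectors $[x]$, so Lemma \ref{Newton} for the identity matrix shows that $u\approx[x]$ for some $x$. Then $v=F\varphi(v)\approx b\,\varphi(u)\approx b[x]$, and hence $v=\psi(x)$.

By the uniqueness in Lemma \ref{Newton}, $\psi$ is compatible with addition and scalars. For the same reason, $g(b)\approx b[g]$ implies $g(\psi(x))=\psi(gx)$, so that $\psi$ descends to $V_2$, and $H\cdot p_2^*b\approx p_1^*b$ implies $\gamma(p_2^*\psi(x))=p_1^*\psi(x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Components}]
Let $\cT^0$ be the component containing $t_\rho$ and $t_{\rho'}$. Consider the vector space axioms for $\cS$, the linearity of $\gamma$, the cocycle condition, and the condition that $\gamma$ is the identity on the diagonal. Each is an equality between two morphisms of finite \'etale covers of $Z\times\cT^0$, where $Z$ is a fibre power of $V_2$ over $X$. By Lemma \ref{Fibre}, each holds over $Z\times\{t_\rho\}$. This subspace meets every connected component of $Z\times\cT^0$, as $C$ is algebraically closed. So the equalities hold everywhere.

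By \'etale descent, we obtain an $\F_q$-local system on $X\times\cT^0$. Its fibres at $t_\rho$ and $t_{\rho'}$ are $\LL_\rho$ and $\LL_{\rho'}$, again by Lemma \ref{Fibre}. They are isomorphic by Lemma \ref{Rigidity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
An isomorphism class of local systems accounts for at most $q^{n^2}$ homomorphisms, so it is enough to count isomorphism classes. Assume first that $X$ is smooth; we may suppose $d\geq 1$. By Proposition \ref{Components}, Lemma \ref{Bezout} and \eqref{Dimension}, the number of classes is at most
\[
(p+2)^{\dim\mathcal{E}}\leq p^{2\dim\mathcal{E}}\leq q^{2c^{e+1}n^2}\ .
\]

In general, choose a proper surjection $f:X'\to X$ with $X'$ smooth, by resolving the singularities of $X_{\mathrm{red}}$, \cite[Theorem 5.2.2]{TemkinRes}. A local system $\LL$ on $X$ is determined up to isomorphism by $f^*\LL$ and its descent datum. Indeed, let $I\to X$ be the finite \'etale space of isomorphisms between two local systems. An isomorphism of their pullbacks which respects descent data is an open and closed subset of $I\times_XX'$ that is a union of fibres of the closed surjection $I\times_XX'\to I$. It is thus the preimage of an open and closed subset of $I$, of degree one over $X$.

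The monodromy groups of $f^*\LL$ on the finitely many components of $X'$ are subgroups of that of $\LL$, so the smooth case bounds the number of possible $f^*\LL$. A descent datum is determined by its value at one point of each connected component of $X'\times_XX'$, which leaves at most $q^{cn^2}$ possibilities.
\end{proof}

\section{Applications}\label{Applications}

To pass from counting to generation, we use P. Hall's argument for products of simple groups, \cite{Hall}, and the probabilistic argument of Mann, \cite{Mann}.

\begin{proof}[Proof of Theorem \ref{ThmA}]
Each $\rho$ has finite image, and so takes values in a finitely generated subring of $A$. Such a ring is residually finite. Hence it is enough to consider finite local rings $A$ of residue characteristic $p$. Let $\Pi$ be the quotient of $\pi$ by the common kernel of all these $\rho$. We have to show that $\Pi$ is topologically finitely generated.

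Let $\bar\rho:\pi\to\GL_n(\bar\F_p)$ be the semisimplification of the reduction of $\rho$, and $G$ its image. Then $G$ has no nontrivial normal $p$-subgroup. In the notation of Theorem \ref{LP}, $G_3=1$, and $G_2$ is abelian of order prime to $p$. As $G$ permutes the weight spaces of $G_2$, the centralizer of $G_2$ has index $\leq n!$.

By Theorem \ref{ThmB}, $\pi$ has only finitely many open subgroups of any given index. So the intersection $\pi'$ of all open subgroups of index $\leq\max(J(n),n!)$ is open and normal. It is the fundamental group of a connected proper space, and Theorem \ref{ThmB} applies to it. For every $\rho$, the group $\bar\rho(\pi')$ is normal in $G_1$ and centralizes $G_2$. Its centre is therefore of order prime to $p$, and its quotient by the centre is a product of simple groups of Lie type in characteristic $p$.

Let $\Pi'$ be the image of $\pi'$ in $\Pi$; it suffices to treat this group. Let $Q\subset\Pi'$ be the common kernel of all $\bar\rho$, which is a pro-$p$ group. Let $Z$ be the centre of $\bar\Pi=\Pi'/Q$. Then $Z$ has order prime to $p$. The group $\bar\Pi/Z$ is a subdirect product of non-abelian simple groups, and hence a direct product $\prod_\alpha S_\alpha$. Each $S_\alpha$ is of Lie type in characteristic $p$, and is a subquotient of a finite subgroup of $\GL_n(\bar\F_p)$. We proceed in three steps.

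\emph{The group $\bar\Pi/Z$ is finitely generated.} The Lie ranks of the $S_\alpha$ are bounded in terms of $n$ and $p$. To see this, fix an odd prime $\ell\neq p$. A finite $\ell$-subgroup of $\GL_n(\bar\F_p)$ is monomial, and so is generated by $2n$ elements. On the other hand, a group of large Lie rank has a large alternating subquotient, through its Weyl group, and so has a large elementary abelian $\ell$-subquotient.

By the adjoint representation, each $S=S_\alpha$ therefore embeds in $\GL_{n'}(\F_q)$ with $n'$ bounded and $q\leq|S|$. Theorem \ref{ThmB} gives an integer $k$, independent of $S$, such that at most $|S|^k$ factors are isomorphic to $S$. Identify these factors with $S$, and attach to them pairwise distinct labels in $S^k$. Fix also a pair of generators of $S$, cf. \cite{Steinberg}. The pair and the label define a surjection onto $S_\alpha$ from the free group on $k+2$ letters. These surjections have pairwise distinct kernels, because an automorphism of $S$ fixing the pair is trivial. As the $S_\alpha$ are non-abelian simple, the free group has dense image in $\prod_\alpha S_\alpha$.

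\emph{The group $\bar\Pi$ is finitely generated.} Its abelianization is a quotient of $Z$, so has order prime to $p$, and is finitely generated by Theorem \ref{Tame}. Take a finitely generated closed subgroup which surjects onto both $\bar\Pi/Z$ and $\bar\Pi^{\mathrm{ab}}$. As $Z$ is central, it contains all commutators, and so is equal to $\bar\Pi$.

\emph{The group $\Pi'$ is finitely generated.} We count the maximal open subgroups $\Theta\subset\Pi'$ which do not contain $Q$. The image of $\Pi'$ in the permutations of $\Pi'/\Theta$ is a primitive group, in which $Q$ has nontrivial image. A minimal normal subgroup $M$ inside this image is an elementary abelian $p$-group, acting simply transitively. So $M$ is a simple $\F_p[\Pi']$-module, and $\Theta$ is the stabilizer of $0$ for an affine action of $\Pi'$ on $M$.

By the Jordan--H\"older theorem, $M$ is a $\Pi'$-equivariant subquotient of $\rho(Q)$ for a single $\rho$. Filter $\rho(Q)$ by the powers of the maximal ideal of $A$, and filter its reduction by a composition series of the residual representation. The graded pieces embed into sums of representations of dimension $\leq n^2$ over the residue field. Thus the simple constituents of $M\otimes\bar\F_p$ have dimension $\leq n^2$. In other words, $M$ has dimension $\leq n^2$ over the field $\F_q=\End_{\Pi'}(M)$. Given this dimension, $\Theta$ is determined by a homomorphism $\pi'\to\GL_{n^2+1}(\F_q)$, and $q\leq|M|=[\Pi':\Theta]$. By Theorem \ref{ThmB}, there is a $k$ such that, for all $i$, at most $n^2i^k$ of the subgroups $\Theta$ have index $i$.

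The set of $u$-tuples in $\Pi'$ which are contained in some $\Theta$ has Haar measure at most $\sum_{i\geq2}n^2i^{k-u}$, and this is $<1$ for large $u$. A tuple outside this set, together with lifts of generators of $\bar\Pi$, lies in no maximal open subgroup. Hence it generates $\Pi'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorA}]
Take generators of the group $\Gamma$ given by Theorem \ref{ThmA} in dimension $2n$. Let $\rho_1$ and $\rho_2$ have dimension $\leq n$. By compactness, $\rho=\rho_1\oplus\rho_2$ preserves an $\OO_E$-lattice. Reducing modulo the powers of a pseudo-uniformizer, we see that $\rho(\Gamma)$ is dense in $\rho(\pi)$. So any $\Gamma$-equivariant map from $\rho_1$ to $\rho_2$ is $\pi$-equivariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
By compactness and Nakayama's lemma, it suffices to bound the number of generators of the $\F_p$-algebra $\Lambda=\F_p[G]$, uniformly over the finite quotients $G$ of $\pi_e$. Let $k\geq c^{e+2}$ be an integer, with $c\geq 1$ as in Theorem \ref{ThmB}. By Wedderburn's theorem, $\Lambda=\Lambda_0\oplus\mathfrak{r}$, where $\mathfrak{r}$ is the radical and $\Lambda_0$ is a semisimple subalgebra.

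The number of simple factors of $\Lambda_0$ isomorphic to $M_n(\F_q)$ is at most $q^{kn^2}=|M_n(\F_q)|^k$. The ring $M_n(\F_q)=\End_{\F_q}(\F_{q^n})$ is generated by two elements, namely a generator of $\F_{q^n}^\times$ and the $q$-th power map. Labelling the factors as in the previous proof, and using the Chinese remainder theorem, we find that $\Lambda_0$ is generated by $k+2$ elements.

It remains to bound the number of generators of the $\Lambda_0$-bimodule $\mathfrak{r}/\mathfrak{r}^2$. This number does not change under extension of scalars to a splitting field $\F_q$. Let $M$ and $M'$ be simple $\F_q[G]$-modules, of dimensions $n$ and $n'$. The simple bimodule $\Hom_{\F_q}(M,M')$ has multiplicity $nn'$ in the free bimodule of rank one, and multiplicity $\mu=\dim\Ext^1_{\F_q[G]}(M,M')$ in $\mathfrak{r}/\mathfrak{r}^2\otimes\F_q$. The extensions of $M^{\oplus n'}$ by $M'^{\,\oplus n}$ give at least $q^{nn'\mu}$ distinct homomorphisms $\pi\to\GL_{2nn'}(\F_q)$, whose images satisfy $\lambda\leq e+1$. Theorem \ref{ThmB} yields
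\[
nn'\mu\leq k(2nn')^2\ ,
\]
that is, $\mu\leq4k\,nn'$. So $\mathfrak{r}/\mathfrak{r}^2$ is generated by $4k$ elements, and $\Lambda$ by $5k+2$ elements.
\end{proof}

\section{Miscellany}\label{Miscellany}

The first lemma is a nonarchimedean bound of Milnor--Thom type; see \cite{BasuPatel} for related estimates. We need a version that is explicit in the dimension and independent of the number of inequalities.

\begin{lem}\label{Bezout}
Let $f_1,\ldots,f_s\in C[t_1,\ldots,t_D]$ have degree $\leq\delta$, where $\delta\geq 1$. Then the affinoid
\[
\cT=\{t\in\B^D:|f_j(t)|\leq1\text{ for all }j\}
\]
has at most $\delta^D$ connected components.
\end{lem}

\begin{proof}
Include the coordinates among the $f_j$, so that $(f_j):\cT\to\B^s$ is a closed immersion. The image $A$ of $\OO_C\langle X_1,\ldots,X_s\rangle$ in $\OO(\cT)$ defines a flat formal model, whose special fibre is a closed subscheme of $\mathbb{A}^s$ of dimension $\leq D$. The residue field is infinite, so some linear projection $\mathbb{A}^s\to\mathbb{A}^D$ is finite on this subscheme. Lift the projection to $\OO_C$. As $\mm/p$ is a nil ideal and $A$ is $p$-adically complete, the resulting map $\cT\to\B^D$ is finite. Every connected component of $\cT$ has dimension $D$, so it maps onto $\B^D$, and meets the fibre over $0$. The points of this fibre are isolated common zeros of $D$ polynomials of degree $\leq\delta$ in $D$ variables. By B\'ezout's inequality, there are at most $\delta^D$ of them.
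\end{proof}

Next, local systems on a proper space do not move in families.

\begin{lem}\label{Rigidity}
Let $X$ be smooth, proper and connected over $C$, let $\cT$ be a connected smooth affinoid, and let $\LL$ be an $\F_q$-local system on $X\times\cT$. Then the fibres $\LL_t$, $t\in\cT(C)$, are all isomorphic.
\end{lem}

\begin{proof}
Fix $t_0$, and let $\mathbb{H}$ be the local system of $\F_q$-linear maps from the pullback of $\LL_{t_0}$ to $\LL$. The direct image of an $\F_p$-local system under a proper smooth morphism of rigid spaces over $C$ is a local system, \cite[Theorem 10.5.1]{Berkeley}. The stalk at $t$ of the direct image of $\mathbb{H}$ on $\cT$ is $\Hom(\LL_{t_0},\LL_t)$, by \cite[Proposition 2.6.1]{Huber}. Let $\cT'\to\cT$ be a connected finite \'etale cover on which this direct image is constant. Then the identity of $\LL_{t_0}$ extends to a morphism of local systems on the connected space $X\times\cT'$. It is an isomorphism on one fibre, and hence everywhere.
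\end{proof}

Finally, we state the two theorems used in Section \ref{Applications}.

\begin{thm}[{\cite[Theorem 0.2]{LarsenPink}}]\label{LP}
For every $n$, there is a constant $J(n)$ such that any finite subgroup $G\subset\GL_n(\bar\F_p)$ has normal subgroups $G_3\subset G_2\subset G_1$ with the following properties: $[G:G_1]\leq J(n)$; the group $G_1/G_2$ is a possibly empty product of finite simple groups of Lie type in characteristic $p$; the group $G_2/G_3$ is abelian of order prime to $p$; and $G_3$ is a $p$-group.
\end{thm}

\begin{thm}[\cite{AHLS}]\label{Tame}
Let $X$ be a connected quasicompact and quasiseparated rigid space over $C$. Then the tame fundamental group $\pi_1^{\mathrm t}(X/C)$ is topologically finitely generated. In particular, so is the maximal prime-to-$p$ quotient of $\pi_1(X)$.
\end{thm}

\begin{thebibliography}{99}

\bibitem{Achinger}
P.~Achinger.
\newblock Wild ramification and $K(\pi,1)$ spaces.
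\newblock {\em Invent. Math.}, 210:453--499, 2017.

\bibitem{AHLS}
P.~Achinger, K.~H\"ubner, M.~Lara, and J.~Stix.
\newblock Tame fundamental groups of rigid spaces.
\newblock 2026. arXiv:2608.12601.

\bibitem{BasuPatel}
S.~Basu and D.~Patel.
\newblock VC density of definable families over valued fields.
\newblock 2018. arXiv:1804.06429.

\bibitem{BGR}
S.~Bosch, U.~G\"untzer, and R.~Remmert.
\newblock {\em Non-Archimedean analysis}.
\newblock Springer-Verlag, Berlin, 1984.

\bibitem{Faltings}
G.~Faltings.
\newblock $p$-adic Hodge theory.
\newblock {\em J. Amer. Math. Soc.}, 1:255--299, 1988.

\bibitem{Hall}
P.~Hall.
\newblock The Eulerian functions of a group.
\newblock {\em Quart. J. Math.}, 7:134--151, 1936.

\bibitem{Huber}
R.~Huber.
\newblock {\em \'Etale cohomology of rigid analytic varieties and adic spaces}.
\newblock Vieweg, Braunschweig, 1996.

\bibitem{Katz}
N.~M. Katz.
\newblock $p$-adic properties of modular schemes and modular forms.
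\newblock In {\em Modular functions of one variable III}, Lecture Notes in Math. 350, pages 69--190. Springer, 1973.

\bibitem{Kiehl}
R.~Kiehl.
\newblock Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie.
\newblock {\em Invent. Math.}, 2:191--214, 1967.

\bibitem{LarsenPink}
M.~Larsen and R.~Pink.
\newblock Finite subgroups of algebraic groups.
\newblock {\em J. Amer. Math. Soc.}, 24:1105--1158, 2011.

\bibitem{Luetkebohmert}
W.~L\"utkebohmert.
\newblock Riemann's existence problem for a $p$-adic field.
\newblock {\em Invent. Math.}, 111:309--330, 1993.

\bibitem{Mann}
A.~Mann.
\newblock Positively finitely generated groups.
\newblock {\em Forum Math.}, 8:429--459, 1996.

\bibitem{MazurRoberts}
B.~Mazur and L.~Roberts.
\newblock Local Euler characteristics.
\newblock {\em Invent. Math.}, 9:201--234, 1970.

\bibitem{Perfectoid}
P.~Scholze.
\newblock Perfectoid spaces.
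\newblock {\em Publ. Math. IH\'ES}, 116:245--313, 2012.

\bibitem{Scholze}
P.~Scholze.
\newblock $p$-adic Hodge theory for rigid-analytic varieties.
\newblock {\em Forum Math. Pi}, 1:e1, 2013.

\bibitem{Berkeley}
P.~Scholze and J.~Weinstein.
\newblock {\em Berkeley lectures on $p$-adic geometry}.
\newblock Annals of Mathematics Studies 207. Princeton University Press, 2020.

\bibitem{Steinberg}
R.~Steinberg.
\newblock Generators for simple groups.
\newblock {\em Canad. J. Math.}, 14:277--283, 1962.

\bibitem{Tate}
J.~Tate.
\newblock $p$-divisible groups.
\newblock In {\em Proc. Conf. Local Fields (Driebergen, 1966)}, pages 158--183. Springer, 1967.

\bibitem{Temkin}
M.~Temkin.
\newblock On local properties of non-Archimedean analytic spaces.
\newblock {\em Math. Ann.}, 318:585--607, 2000.

\bibitem{TemkinRes}
M.~Temkin.
\newblock Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case.
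\newblock {\em Duke Math. J.}, 161:2207--2254, 2012.

\end{thebibliography}

\end{document}
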